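\documentclass[a4paper,11pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fox}{\rightsquigarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}

\title[Operations on based loops and holomorphs of free groups]{Operations on based loops and the unstable homology of holomorphs of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

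\begin{abstract}
String topology operations computed for special families of graphs are known to detect special classes in the unstable homology of $\Aut(F_n)$ and of the holomorph $\Hol(F_n)$. Working rationally with based loops on the classifying space of a free group, we determine all natural operations and show that they account for all of the homology. In every degree, the rational homology of $\Aut(F_n)$ and $\Hol(F_n)$ is the Chevalley--Eilenberg cohomology of these operations. For $\Aut(F_n)$, the resulting complex has total dimension at most $(n+2)!$, which is the least possible up to a polynomial factor. In the top degree, it identifies the homology with a space of functions on a symmetric group satisfying a three-term equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The operations of string topology are parametrized by the homology of moduli spaces of surfaces or, in the theories of Hepworth and Lahtinen \cite{HL} and of Bianchi \cite{Bianchi}, of graphs. The basic moduli spaces of graphs are the classifying spaces of the groups $\Gamma_{n,s}$ of homotopy classes of self-equivalences of a connected graph of rank $n$ fixing $s$ points. These include
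\[
\Gamma_{n,0}=\Out(F_n),\qquad \Gamma_{n,1}=\Aut(F_n),\qquad \Gamma_{n,2}=\Hol(F_n)=F_n\rtimes\Aut(F_n).
\]
Lahtinen \cite{Lahtinen} showed that information can flow from the operations back to the groups. By computing the operations for graphs made of parallel strings, he found many mod $2$ classes in the unstable homology of $\Hol(F_n)$ and in the twisted homology of $\Aut(F_n)$. It is natural to ask whether there is a setting in which all operations can be computed, and in which they see all of the homology.

Rationally, the homology of $\Aut(F_n)$ vanishes in positive degrees up to about $4n/5$ \cite{HV,Galatius}, and above degree $2n-2$. In between it is very large. Borinsky and Vogtmann \cite{BV} proved that the alternating sum of the Betti numbers of $\Out(F_n)$ is asymptotic to
\begin{equation}\label{eq:euler}
-e^{-1/4}\,(n/e)^n/(n\log n)^2 .
\end{equation}
Individual groups are computed from Kontsevich's graph complex \cite{Kontsevich,CV,CKV}, which is exponentially larger than \eqref{eq:euler}. The furthest computations, by Grego, V\'itek and Willwacher \cite{GVW}, reach $\Aut(F_7)$, $\Out(F_8)$ and the top degree for $\Out(F_9)$. The introduction of \cite{GVW} surveys the known classes, including the Morita classes recently shown to be non-zero by Kupers, Miller and Patzt.

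The purpose of this paper is to give a positive answer to the above question over $\Q$. Let $V$ be a symplectic vector space of countable dimension, let $S$ be a finite set, and let $E=V\oplus\Q^S$, with $\Q^S$ in the radical of the form. Write $L$ for the free Lie algebra and $T$ for the tensor algebra on $E$. When $S$ is empty, $T$ is the limit as $g\to\infty$ of the associated graded of $H_*(\Omega B\pi)=\Q[\pi]$, where $\pi$ is the fundamental group of a surface of genus $g$ with one boundary component. The leading term of the intersection pairing of based loops \cite{MT} is
\begin{equation}\label{eq:fox}
(y_1\cdots y_p)\fox(x_1\cdots x_q)=\langle y_p,x_1\rangle\, y_1\cdots y_{p-1}x_2\cdots x_q .
\end{equation}
The natural symmetries of the situation are the group $\Sp=\Sp(V)$ and the Lie algebra $\h$ of symplectic derivations of positive degree, recalled in section~\ref{sec:graphs}.

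\begin{definition}
Let $M$ be one of the modules $L^{\otimes r}$, $\Lambda^rL$ or $T^{\otimes r}$, or a similar construction. Let $M_n^S\subset M$ be spanned by the tensors which contain $2n$ letters from $V$ and each element of $S$ exactly once. An \emph{operation} is an $\Sp$-invariant linear functional on $M^S_n$ which vanishes on $M_n^S\cap\h M$. We write $\Op_n^S(M)$ for the space of operations.
\end{definition}

The operations form the degree $0$ cohomology of a complex $C(M)_n^S$ of graphs. For $M=L^{\otimes r}$, these are graphs with $r$ roots. Our first result computes this complex in all degrees.

\begin{theorem}\label{thm:ops}
The homology of $C(L^{\otimes r})_n^S$ is concentrated in degree $0$, where it is dual to $\Op_n^S(L^{\otimes r})$. For $r\geq1$ there is an isomorphism
\[
\Op_n^S(L^{\otimes r})\cong\bigoplus_{a=2}^r\Op_{n-1}^S(L^{\otimes a-2}\otimes T\otimes L^{\otimes r-a})\ \oplus\ \bigoplus_{w\in S}\Op_n^{S\setminus w}(L^{\otimes r-1}).
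\]
The $a$-th summand is included by replacing the inputs $\xi_1$ and $\xi_a$ with $\xi_a\fox\xi_1$, and the summand indexed by $w$ is included by taking the coefficient of $w$ in $\xi_1$.
\end{theorem}

Since $T\cong\bigoplus_i\Sym^iL$, this recursion builds every operation from the pairing \eqref{eq:fox}, the Poincar\'e--Birkhoff--Witt projections and the coefficients of the letters of $S$. Precomposition with the Chevalley--Eilenberg differential makes $\Op_n^S(\Lambda^\bullet L)$ a cochain complex. Our main theorem identifies its cohomology and bounds its size.

\begin{theorem}\label{thm:model}
Let $n\geq1$ and $s=|S|$. For every $j\geq1$,
\[
H_{2n+s-j}(\Gamma_{n,s+1};\Q)\cong H^j\big(\Op_n^S(\Lambda^\bullet L)\big).
\]
The complex $\Op_n^S(\Lambda^\bullet L)$ has total dimension at most $(n+2)\,(n+s+1)!$.
\end{theorem}

For $\Aut(F_n)$ the bound is $(n+2)!$. The rational homology of $\Out(F_n)$ is a summand of that of $\Aut(F_n)$ \cite[Theorem~2.4]{CHKV}. By \eqref{eq:euler}, no complex computing $H_*(\Aut(F_n);\Q)$ can therefore be smaller than this bound by more than a factor $O(n^{9/2}\log^2n)$.

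In the top degree the answer takes a particularly simple form. Write $u\mapsto\bar u$ for the antipode of $T$.

\begin{theorem}\label{thm:top}
Let $n\geq1$ and $s=|S|$. Then $H_{2n-2+s}(\Gamma_{n,s+1};\Q)$ is isomorphic to the space of all $F\in\Op_{n-1}^S(T)$ such that $F(\bar u)=F(u)$ for all $u$ and
\begin{equation}\label{eq:threeterm}
F\Big(\sum_{\mathrm{cyc}}\xi_1\,(\xi_2\fox\xi_3-\xi_3\fox\xi_2)\Big)=0
\qquad\text{for all }\xi_1,\xi_2,\xi_3\in L .
\end{equation}
Such an $F$ is determined by its values on $(n-1+s)!$ explicit words indexed by permutations.
\end{theorem}

\begin{example}
Two cases illustrate the theorems.
\begin{enumerate}
\item For $n=1$, the space $\Op_0^S(T)$ is spanned by the functional with value $1$ on every ordering of $S$. It satisfies the conditions of Theorem~\ref{thm:top} precisely when $s$ is even. This recovers the computation of $H_s(\Gamma_{1,s+1};\Q)$ in \cite{CHKV}.
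\item In \cite{GVW}, the group $H_{15}(\Out(F_9);\Q)$ is obtained as the kernel of a matrix with $351\,644\,414$ columns. By Corollary~\ref{cor:bounds} below, it is a subquotient of a space of operations of dimension at most $645\,120$.
\end{enumerate}
\end{example}

Several of the ideas have precedents. The cancellation behind Theorem~\ref{thm:ops} is a Lie analogue of Kontsevich's computation of the homology of commutative graphs with external vertices; see \cite{LV}. Theorems~\ref{thm:model} and~\ref{thm:top} play the role for Lie graphs which is played for commutative graphs by Willwacher's identification of $H^0(\mathrm{GC}_2)$ with the Grothendieck--Teichm\"uller Lie algebra \cite{Willwacher}, and for ribbon graphs by B\"odigheimer's slit models \cite{Bodigheimer}. The pairing \eqref{eq:fox} and its relation to derivations are due to Massuyeau and Turaev \cite{MT}. The rewriting in section~\ref{sec:ops} adapts the normal ordering of solutions of the classical Yang--Baxter equation used by Enriquez \cite{Enriquez}.

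The results have limits. They are rational, and so say nothing new about the mod $2$ classes of \cite{Lahtinen}. They reduce the Betti numbers to linear algebra of nearly minimal size, but they do not evaluate them, and they do not determine the optimal stable range.

Section~\ref{sec:graphs} sets up the graph complexes, and section~\ref{sec:vanishing} proves the vanishing statement in Theorem~\ref{thm:ops}. In section~\ref{sec:ops} we compute the operations and bound their number. Section~\ref{sec:applications} contains the applications to $\Aut(F_n)$, $\Hol(F_n)$ and $\Out(F_n)$.

\subsection*{Notation and conventions}
All vector spaces and homology groups are over $\Q$. We fix a symplectic basis $a_1,b_1,a_2,b_2,\ldots$ of $V$, and $\Sp$ is the union of the groups $\Sp_{2g}(\Q)$. A \emph{letter} is one of these basis vectors or an element of $S$. We regard $L$ as a subspace of $T$, and write $\ad$ for the action of $T$ on $L$ extending the adjoint action. The symmetric group on $n$ letters is $\Sigma_n$.

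\section{The graph complexes}\label{sec:graphs}

A \emph{tree} is a finite unitrivalent tree with cyclically ordered vertices and with leaves labelled by elements of $E$. Trees are taken modulo multilinearity, antisymmetry and the IHX relation. Choosing a leaf $\ell$ as the root turns the rest of a tree $X$ into an element $X_\ell\in L$. If $x_\ell$ denotes the label of $\ell$, then
\[
X(v)=\sum_\ell\langle v,x_\ell\rangle X_\ell\qquad(v\in E)
\]
defines a derivation of $L$ and of $T$. The bracket $[X,Y]$ of two trees is obtained by applying this derivation to the labels of $Y$. We let $\h$ be the Lie algebra spanned by the trees with at least three leaves. It acts on $L$ and $T$, and acts trivially on $E=L/[L,L]$.

Let $\beta$ be a new letter, orthogonal to everything. If $M$ is one of our modules, let $\partial M$ be the part of $M(E\oplus\Q\beta)$ which is linear in $\beta$. It is an $\h$-module, with $\h$ killing $\beta$. We will use the isomorphisms of $\h$-modules
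\begin{equation}\label{eq:pbw}
\bigoplus_{i\geq0}\Sym^iL\xrightarrow{\ \cong\ }T\xrightarrow{\ \cong\ }\partial L ,
\end{equation}
where the first map is symmetrization and the second is $u\mapsto\ad(u)\beta$.

For $\xi\in L$, let $X_\xi$ be the tree obtained from $\xi$ by labelling the root with $\beta$. When $\xi$ is a letter, $X_\xi$ has two leaves and acts by $v\mapsto\langle v,\xi\rangle\beta$. For all $X\in\h$ we have $[X,X_\xi]=X_{X(\xi)}$. Hence
\begin{equation}\label{eq:D}
D\colon L\otimes M\longrightarrow\partial M,\qquad \xi\otimes m\longmapsto X_\xi(m)
\end{equation}
is equivariant for $\h$ and $\Sp$.

\begin{lemma}\label{lm:fox}
For all $\xi,\zeta,\zeta'\in L$ we have
\begin{enumerate}
\item $[\zeta,\zeta']\fox\xi=\zeta(\zeta'\fox\xi)-\zeta'(\zeta\fox\xi)$;
\item $\xi\fox\zeta=-\overline{\zeta\fox\xi}$;
\item $X_\xi(\zeta)=\ad(\zeta\fox\xi)\beta$.
\end{enumerate}
\end{lemma}
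\begin{proof}
Part (1) is immediate from \eqref{eq:fox}. The same formula gives $\overline{u\fox v}=-\bar v\fox\bar u$ for words $u$ and $v$. Since the antipode is $-1$ on $L$, part (2) follows.

By (1), both sides of (3) are derivations in $\zeta$, so we may take $\zeta$ to be a letter $y$. Let $\xi$ be a Lie monomial. For each leaf $\ell$ of $\xi$, write $\xi=\ad(u_\ell)x_\ell$, where $u_\ell$ records the branches along the path from the root to $\ell$. Rooting $X_\xi$ at $\ell$ gives $\ad(\bar u_\ell)\beta$. The words in the expansion of $\xi$ which begin with the leaf $\ell$ add up to $x_\ell\bar u_\ell$. Thus both sides of (3) equal $\sum_\ell\langle y,x_\ell\rangle\ad(\bar u_\ell)\beta$.
\end{proof}

Now consider the $\Sp$-coinvariants of the Chevalley--Eilenberg complex $\Lambda^*\h\otimes M$. By Weyl's fundamental theorems, $(V^{\otimes2q})_{\Sp}$ has a basis indexed by the perfect matchings of $2q$ points. A matching is represented by placing $a_i$ and $b_i$ on its $i$-th pair, and reversing a pair changes the sign. Accordingly, a \emph{diagram} of degree $p$ and type $(n,S)$ is the class of a tensor
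\[
X_1\wedge\cdots\wedge X_p\otimes m
\]
in which each element of $S$ and each of $a_1,b_1,\ldots,a_{n+p},b_{n+p}$ occurs exactly once. We call $a_i$ and $b_i$ \emph{partners}.

A diagram determines a graph with vertices $X_1,\ldots,X_p,m$ and with one edge for each pair of partners. We stress that all of $m$ counts as a single vertex. The differential is a signed sum over the edges joining distinct vertices. Each term contracts the edge, grafting a tree onto another tree or onto $m$. This preserves the type and the number of components.

\begin{definition}
We let $C(M)_n^S$ be the complex spanned by the connected diagrams of type $(n,S)$, and we write $B_n^S(M)$ for its homology in degree $0$.
\end{definition}

The complex $C(M)_n^S$ is finite-dimensional. It is an exact functor of $M$ with respect to $\h$-equivariant maps of Schur functors in $E$. Such maps do not change which letters lie in $m$, and so they preserve connectedness. Disconnected diagrams of degree $1$ have zero boundary, so $B_n^S(M)$ is the linear dual of $\Op_n^S(M)$.

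For $M=E$ and $n\geq1$, the letter $m$ of a connected diagram lies in $V$, and its partner marks a leaf of one of the trees. Thus $C(E)_n^S$ is the complex of connected hairy Lie graphs of rank $n$ with $|S|+1$ distinguishable hairs. We will use the following forms of Kontsevich's theorem.

\begin{theorem}[{\cite{Kontsevich,CV}, \cite[Theorem~11.1]{CKV}}]\label{thm:kontsevich}
For $n\geq1$ and $s=|S|$, the group $H_p(C(E)_n^S)$ is dual to $H_{2n+s-1-p}(\Gamma_{n,s+1})$. For $S=\emptyset$ and $n\geq2$, the group $H_{2n-3}(\Out(F_n))$ is isomorphic to the space of $\Sp$-invariant functionals on trees with $2n$ leaves which vanish on $[\h,\h]$. \qed
\end{theorem}

\section{A vanishing result}\label{sec:vanishing}

The following proposition removes one root from a graph.

\begin{proposition}\label{prop:cancel}
Let $M=L^{\otimes r}$ with $r\geq0$. Then $C(L\otimes M)_n^S$ has a subcomplex
\[
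A\cong C(\partial M)_{n-1}^S\oplus\bigoplus_{w\in S}C(M)_n^{S\setminus w}
\]
whose inclusion is a quasi-isomorphism.
\end{proposition}
\begin{proof}
As a graded vector space, $C(L\otimes M)_n^S$ is a direct sum $K_1\oplus K_2\oplus K_3\oplus K_4$. The four summands are spanned by the connected diagrams $X_1\wedge\cdots\wedge X_p\otimes\xi\otimes m$ in which, respectively,
\begin{enumerate}
\item $\xi$ is an element of $S$;
\item $\xi$ is a letter of $V$ whose partner lies in $m$;
\item $\xi$ is a letter of $V$ whose partner lies in one of the $X_i$;
\item $\xi$ has length at least $2$.
\end{enumerate}
In the first two cases no edge joins $\xi$ to a tree, so the differential leaves $\xi$ alone, and $K_1$ and $K_2$ are subcomplexes. Deleting $\xi$ identifies $K_1$ with $\bigoplus_wC(M)_n^{S\setminus w}$. In $K_2$ we may arrange that $\xi$ is some $b_i$. Deleting it and replacing $a_i$ with $\beta$ identifies $K_2$ with $C(\partial M)_{n-1}^S$. Both identifications respect connectedness, because $\xi\otimes m$ is a single vertex. We set $A=K_1\oplus K_2$.

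Grafting onto $\xi$ only makes it longer, so $K_4$ is a subcomplex. The differential maps $K_3$ into $K_2\oplus K_3\oplus K_4$, and its component in $K_4$ is the contraction of the edge at $\xi$. Hence the quotient by $A$ is the mapping cone of this contraction.

A diagram in $K_3$ has a distinguished tree, the one containing the partner of $\xi$, and this tree has a distinguished leaf. The contraction removes the tree and replaces $\xi$ with the Lie word obtained by rooting the tree at that leaf. Rooting is an isomorphism from the space of trees with at least three leaves, one of them distinguished, onto $[L,L]$. Moreover, a graph is connected if and only if it is connected after contracting an edge. The contraction $K_3\to K_4$ is therefore bijective, and its cone is acyclic.
\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $M$ be a direct sum of modules $S_\lambda L$, where $S_\lambda$ denotes a Schur functor. Then $H_p(C(M)_n^S)=0$ for all $p>0$ and all $n$ and $S$.
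\end{theorem}
\begin{proof}
We use induction on $2n+|S|$. The complexes with $n<0$ are zero. Since $S_\lambda L$ is a summand of a tensor power of $L$, it suffices to treat $M=L^{\otimes r}$.

If $r=0$, the vertex $m$ has no letters, so a connected diagram contains no trees and has degree $0$. If $r\geq1$, we apply Proposition~\ref{prop:cancel}. By the Leibniz rule and \eqref{eq:pbw},
\begin{equation}\label{eq:leibniz}
\partial(L^{\otimes r-1})\cong\bigoplus_{a=2}^rL^{\otimes a-2}\otimes T\otimes L^{\otimes r-a},
\end{equation}
and this is again a direct sum of Schur functors of $L$. Each summand of $A$ has a smaller value of $2n+|S|$, so the inductive hypothesis applies to it.
\end{proof}

\section{Computation of the operations}\label{sec:ops}

\begin{proof}[Proof of Theorem~\ref{thm:ops}]
The first statement is a case of Theorem~\ref{thm:vanishing}. For the second, let $M=L^{\otimes r-1}$. For $w\in S$, let $\pr_w\colon L\otimes M\to M$ take the coefficient of $w$ in the first factor. This map is equivariant, since $\h L\subset[L,L]$. Together with \eqref{eq:D}, we obtain a map
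\[
(D,(\pr_w))\colon B_n^S(L\otimes M)\longrightarrow B_{n-1}^S(\partial M)\oplus\bigoplus_{w\in S}B_n^{S\setminus w}(M).
\]
We evaluate it on the degree $0$ diagrams of the subcomplex $A$. On $w\otimes m$, the map $\pr_w$ gives $m$ and all other components vanish. On $b_i\otimes m$, the map $D$ replaces $a_i$ with $\beta$ and all $\pr_w$ vanish. So the map restricts to the identification in Proposition~\ref{prop:cancel}, and is therefore an isomorphism.

By Lemma~\ref{lm:fox}(3), the $a$-th component of $D$ with respect to \eqref{eq:leibniz} replaces $\xi_1$ and $\xi_a$ with $\xi_a\fox\xi_1$. The theorem follows by dualizing.
\end{proof}

To bound the number of operations, we treat all exterior powers of $L$ at once. Let $\varepsilon$ be an odd variable with $\varepsilon^2=0$, and let $U$ be the enveloping algebra of the Lie superalgebra $L\oplus\varepsilon L$. Multiplication gives an isomorphism of $\h$-modules
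\[
\Lambda^\bullet L\otimes T\cong U .
\]
In particular $\Lambda^\bullet L$ is a direct summand of $U$. The algebra $U$ is generated by the elements $x$ and $\varepsilon x$, where $x$ is a letter. Thus $B_n^S(U)$ is spanned by the degree $0$ diagrams given by words in these generators.

In such a word, call a letter of $V$ \emph{opening} if its partner lies to its right, and \emph{closing} otherwise. All letters of $S$ count as opening. A word is \emph{normal} if all its opening letters come before all its closing letters. For $T^{\otimes r}$ we read the $r$ words consecutively to decide which letters are opening, and call a tuple normal if each of its words is.

\begin{lemma}\label{lm:normal}
The spaces $B_n^S(U)$ and $B_n^S(T^{\otimes r})$ are spanned by normal elements.
\end{lemma}
\begin{proof}
We use induction on the number of \emph{inversions}, that is, pairs consisting of a closing letter and an opening letter to its right. An element which is not normal contains a closing letter $c$ immediately followed, in the same word, by an opening letter $o$. If both carry $\varepsilon$, they anticommute, and exchanging them removes an inversion. Suppose therefore that at most one of them does.

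Assume first that $o\in V$. Replace the two letters with a single letter, carrying $\varepsilon$ if one of them did. Call its position $q$. Let $p<q$ be the position of the partner of $c$, and let $p'>q$ be that of the partner of $o$. Attach a tree with three leaves to the positions $p$, $q$ and $p'$. This gives a diagram of degree $1$, whose boundary vanishes in $B_n^S$.

The boundary is a signed sum of three terms. In each of them, the letter at one of the three positions is replaced with the commutator of two letters, whose partners are at the other two positions. If the replaced letter carried $\varepsilon$, we may put $\varepsilon$ on either letter of the commutator. Expanding the commutators gives six words:
\begin{itemize}
\item at $q$, the given word and the word with $c$ and $o$ exchanged;
\item at $p$, two words with two opening letters at $p$ and closing letters at $q$ and $p'$;
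\item at $p'$, two words with opening letters at $p$ and $q$ and two closing letters at $p'$.
\end{itemize}
All other letters remain opening or closing as before. In each of the five new words, either an opening letter has moved to the left past $c$, or a closing letter has moved to the right past $o$. So each has fewer inversions than the given word.

If $o\in S$, we argue in the same way, using a tree with one leaf labelled $o$ and its other two leaves attached at $p$ and $q$. The boundary then consists of the first four words above.
\end{proof}

\begin{proposition}\label{prop:size}
Let $s=|S|$. Then
\[
\dim\Op_n^S(T^{\otimes r})\leq\binom{n+s+r-1}{r-1}\binom{n+r-1}{r-1}(n+s)!
\]
for $r\geq1$, and for $n\geq1$ we have
\[
\sum_j\dim\Op_n^S(\Lambda^jL)\leq(n+2)\,(n+s+1)!\,.
\]
\end{proposition}
\begin{proof}
Up to sign, a normal element of $T^{\otimes r}$ is determined by three pieces of data. These are the distribution of the $n+s$ opening letters among the $r$ words, the distribution of the $n$ closing letters, and a bijection from the opening positions to the union of $S$ and the closing positions. This gives the first bound.

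For the second, we may arrange that the opening letters of a normal word are $a_1,\ldots,a_n$ together with the elements of $S$. Let $U_m$ be the multilinear part of the functor $U$ on $m$ letters. By Lemma~\ref{lm:normal}, multiplication gives a surjection
\[
(U_{n+s}\otimes U_n)_{\Sigma_n}\longrightarrow B_n^S(U),
\]
where $\Sigma_n$ renumbers the pairs $a_i,b_i$.

We compute the dimension of the source using characters, written in terms of the power sums $p_k$. The functor $T\cong\Sym^\bullet L$ has character $1/(1-p_1)$. It follows from the identity $\prod(1+x_i)=\prod(1-x_i^2)/\prod(1-x_i)$ that $\Lambda^\bullet L$ has character $(1-p_2)/(1-p_1)$. Thus $U$ has character $(1-p_2)/(1-p_1)^2$, and $U_m$ has character
\[
(m+1)\,p_1^m-(m-1)\,p_1^{m-2}p_2\qquad(m\geq1).
\]
So $U_m$ has dimension $(m+1)!$, a transposition acts on it with trace $-2(m-1)!$, and every other non-trivial permutation has trace $0$. Averaging over $\Sigma_n$ gives
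\[
\dim(U_{n+s}\otimes U_n)_{\Sigma_n}=(n+1)\,(n+s+1)!+2(n-1)\,(n+s-1)!\,.
\]
This is at most $(n+2)\,(n+s+1)!$. Since $\Lambda^\bullet L$ is a summand of $U$, the claim follows.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Applications to automorphism groups and holomorphs}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
The homology of the free Lie algebra $L$ is $E$ in degree $1$ and vanishes in higher degrees. Its Chevalley--Eilenberg complex therefore gives an exact sequence
\[
\cdots\longrightarrow\Lambda^3L\longrightarrow\Lambda^2L\longrightarrow L\longrightarrow E\longrightarrow0
\]
of Schur functors in $E$, all maps in which are $\h$-equivariant. Consider the finite double complex $C_p(\Lambda^jL)_n^S$, with $p\geq0$ and $j\geq1$.

Since $C(-)_n^S$ is exact, the homology in the $j$-direction is $C_p(E)_n^S$, located at $j=1$. By Theorem~\ref{thm:vanishing}, the homology in the $p$-direction is $B_n^S(\Lambda^jL)$, located at $p=0$. The two spectral sequences give
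\[
H_{j-1}\big(C(E)_n^S\big)\cong H_j\big(B_n^S(\Lambda^\bullet L)\big).
\]
Here we have used that $B_n^S(\Lambda^0L)=0$ for $n\geq1$. Dualizing and applying Theorem~\ref{thm:kontsevich} with $p=j-1$ proves the isomorphism. The bound on the dimension is Proposition~\ref{prop:size}.
\end{proof}

The differential of this complex is explicit. Every operation is given by the recursion of Theorem~\ref{thm:ops}, and Lemma~\ref{lm:fox} describes the effect of inserting a bracket into the pairing.

The Hochschild--Serre spectral sequence of the split extension $\Hol(F_n)\to\Aut(F_n)$ gives
\[
H_k(\Hol(F_n))\cong H_k(\Aut(F_n))\oplus H_{k-1}(\Aut(F_n);\Q^n),
\]
where $\Q^n=H_1(F_n)$. Hence the theorem also computes the rational counterparts of the twisted homology groups studied in \cite{Lahtinen}.

\begin{corollary}\label{cor:bounds}
Let $n\geq2$, and let $w$ be a single letter.
\begin{enumerate}
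\item For all $j\geq1$,
\[
H^j\big(\Op_n^{\{w\}}(\Lambda^\bullet L)\big)\cong H_{2n+1-j}(\Aut(F_n))\oplus H_{2n-j}(\Aut(F_n);\Q^n).
\]
\item The groups $H_{2n-3}(\Aut(F_n))$ and $H_{2n-3}(\Out(F_n))$ are subquotients of the space $\Op_n^\emptyset(\Lambda^3L)$, which has dimension at most $2(n-1)\,(n-1)!$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) is the case $s=1$ of Theorem~\ref{thm:model}, and the first claim in (2) is the case $s=0$, $j=3$. For the bound, note that $\Lambda^3L$ is a summand of $L^{\otimes3}$, and that $\partial T\cong T\otimes T$. Proposition~\ref{prop:cancel} applies equally to $M=T$, which is a sum of summands of tensor powers of $L$. Applying it twice gives
\[
\Op_n^\emptyset(L^{\otimes3})\cong\Op_{n-1}^\emptyset(L\otimes T)^{\oplus2}\cong\Op_{n-2}^\emptyset(T\otimes T)^{\oplus2}.
\]
By Proposition~\ref{prop:size}, this space has dimension at most $2(n-1)^2(n-2)!$.
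\end{proof}

\subsection{Applications to the top degree}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
For $n\geq1$ we have $\Op_n^{S'}(\Q)=0$ for every $S'$, and so $\Op_n^{S'}(L)=0$ by Theorem~\ref{thm:ops}. This has two consequences. First, by Theorem~\ref{thm:model}, the group $H_{2n-2+s}(\Gamma_{n,s+1})$ is the space of cocycles in $\Op_n^S(\Lambda^2L)$. Second, by Theorem~\ref{thm:ops}, every $\psi\in\Op_n^S(L\otimes L)$ has the form
\[
\psi(\zeta,\xi)=F(\zeta\fox\xi)
\]
for a unique $F\in\Op_{n-1}^S(T)$.

The antipode commutes with $\h$ and $\Sp$, so $u\mapsto F(\bar u)$ is also an operation. By Lemma~\ref{lm:fox}(2), it corresponds to $(\zeta,\xi)\mapsto-\psi(\xi,\zeta)$. By uniqueness, $\psi$ is alternating if and only if $F(\bar u)=F(u)$ for all $u$.

An alternating $\psi$ is a cocycle if and only if $\sum_{\mathrm{cyc}}\psi([\xi_1,\xi_2],\xi_3)=0$. By Lemma~\ref{lm:fox}(1),
\[
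\sum_{\mathrm{cyc}}[\xi_1,\xi_2]\fox\xi_3
=\sum_{\mathrm{cyc}}\big(\xi_1(\xi_2\fox\xi_3)-\xi_2(\xi_1\fox\xi_3)\big)
=\sum_{\mathrm{cyc}}\xi_1(\xi_2\fox\xi_3-\xi_3\fox\xi_2),
\]
so this condition is \eqref{eq:threeterm}.

Finally, by Lemma~\ref{lm:normal}, $F$ is determined by its values on the words $u\,b_1\cdots b_{n-1}$, where $u$ is an ordering of the set $\{a_1,\ldots,a_{n-1}\}\cup S$.
\end{proof}

In particular, $H_{2n-2}(\Aut(F_n))$ embeds in the space of functions on $\Sigma_{n-1}$, and $H_{2n-1}(\Hol(F_n))$ embeds in the space of functions on $\Sigma_n$. We conclude with a general source of solutions to \eqref{eq:threeterm}.

\begin{corollary}\label{cor:trace}
Every $F\in\Op_{n-1}^S(T)$ which satisfies $F(uv)=F(vu)$ and $F(\bar u)=F(u)$ solves \eqref{eq:threeterm}. Consequently, for every $m\geq2$ there is an injection
\[
H_{2m-3}(\Out(F_m))\hookrightarrow H_{2m}(\Aut(F_{m+1})).
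\]
\end{corollary}
\begin{proof}
By Lemma~\ref{lm:fox}(2), the element $t=\xi_2\fox\xi_3-\xi_3\fox\xi_2$ satisfies $\bar t=t$. Hence
\[
F(\xi_1t)=F(\overline{\xi_1t})=-F(t\xi_1)=-F(\xi_1t),
\]
and each term of \eqref{eq:threeterm} vanishes.

Now let $S=\emptyset$, and let $f$ be a functional on trees with $2m$ leaves as in Theorem~\ref{thm:kontsevich}. Define $F$ on $T_m^\emptyset$ as follows: project to $\Sym^2L$ using \eqref{eq:pbw}, join the roots of the two Lie words to form a tree, and apply $f$.

The first two steps commute with the action of $\h$. The functional $f$ vanishes on $[\h,\h]$. It also vanishes on the bracket of $\h$ with a two-leaved tree, since such trees span the Lie algebra of $\Sp$. Thus $F$ is an operation.

The projection to $\Sym^2L$ commutes with the adjoint action of $L$, and joining the roots kills the image of this action by the IHX relation. So $F$ vanishes on $[L,T]=[T,T]$. The antipode acts as the identity on $\Sym^2L$, so $F(\bar u)=F(u)$. By the first part and Theorem~\ref{thm:top}, $F$ defines a class in $H_{2m}(\Aut(F_{m+1}))$. Every tree is obtained by joining two roots, so $F$ determines $f$.
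\end{proof}

Combined with the top-degree computations for $\Out(F_7)$, $\Out(F_8)$ and $\Out(F_9)$ in \cite{Bartholdi,GVW}, this shows that the groups $H_{14}(\Aut(F_8))$, $H_{16}(\Aut(F_9))$ and $H_{18}(\Aut(F_{10}))$ have dimension at least $1$, $3$ and $24$, respectively.

\end{document}
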